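\documentclass[11pt,abstract=true]{scrartcl}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,amsthm,enumitem}
\usepackage{algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\Plan}{\textnormal{\textsc{Plan}}}
\newcommand{\Batch}{\textnormal{\textsc{Batch}}}
\newcommand{\Spread}{\textnormal{\textsc{Spread}}}
\newcommand{\Sweep}{\textnormal{\textsc{Sweep}}}
\setkomafont{disposition}{\normalfont\bfseries}

\title{Below Two, Above One: Moldable Precedence Scheduling on a Fixed Number of Processors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
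\maketitle

\begin{abstract}
We consider the makespan of nonpreemptive moldable jobs under arbitrary precedence constraints when the number $m$ of processors is fixed. The only assumption is that the work of a job does not decrease with its allocation. For sequential jobs this is the problem $Pm|\mathrm{prec}|C_{\max}$. Graham's ratio $2-1/m$ has been its benchmark since 1966, and the existence of an approximation scheme has been open. For every fixed $m$, we give a deterministic quasi-polynomial-time algorithm with ratio $27/14<1.929$ for moldable jobs and $29/16<1.813$ for sequential jobs. It improves on Graham's ratio for every $m\ge3$. We also show that there is no polynomial-time approximation scheme, even for two processors and sequential jobs of length one or two, unless NP has randomised subexponential-time algorithms. Under the Bansal--Khot variant of the Unique Games Conjecture, every ratio below $21/20$ is NP-hard to achieve for every fixed $m\ge2$.
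\end{abstract}

{\small\noindent\textbf{Keywords.} Moldable scheduling, precedence constraints, fixed number of processors, approximation algorithms, hardness of approximation.}

\section{Introduction}

A task graph is usually far larger than the machine that executes it. It is therefore natural to treat the number of processors as a constant and to ask whether good schedules become easier to find. List scheduling bounds the makespan by the length of a longest path plus the average work per processor. Both terms can be as large as the optimum, so this argument stops at a factor of about two. To do better, a scheduler must complete a constant share of the work while the longest paths advance. Without preemption this is delicate, since one long job can block a processor that many short and urgent jobs need.

We work in the following model.

\begin{definition}[Moldable Precedence Scheduling on $m$ Processors]
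The input is a directed acyclic graph on a set $J$ of $n$ jobs, with a positive rational time $t_j(p)$ for each job $j$ and each $p\in\{1,\ldots,m\}$. A schedule runs each job $j$ on some number $p_j$ of processors for $t_j(p_j)$ consecutive time units, after all its predecessors have finished. At most $m$ processors may be in use at any time. We minimise the makespan, the time at which the last job finishes.
\end{definition}

An instance is \emph{monotone} if the work $p\,t_j(p)$ is nondecreasing in $p$ for every job. We need no convexity assumption. An instance is \emph{sequential} if $t_j(p)=t_j(1)$ for all $j$ and $p$. Sequential instances form the classical problem $Pm|\mathrm{prec}|C_{\max}$. They are monotone and also belong to the convex model of Jansen and Ohnesorge~\cite{JO26}.

\paragraph{Our Results.}
On any fixed number of processors, the factor two can be beaten by a margin that does not shrink as $m$ grows.

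\begin{theorem}\label{thm:alg}
Fix $m\ge2$ and $\varepsilon>0$. There is a deterministic $(\rho_m+\varepsilon)$-approximation for monotone instances and a deterministic $(\rho'_m+\varepsilon)$-approximation for sequential instances, where
\begin{equation}\label{eq:ratios}
\rho_m=2-\frac{m+3}{14m-2}<\frac{27}{14},\qquad
\rho'_m=2-\frac{3m+7}{16m-6}<\frac{29}{16}.
\end{equation}
The running time is $2^{(\log n)^{O(m/\varepsilon)}}$ times a polynomial in the input length.
\end{theorem}

We have $\rho'_m<2-1/m$ for every $m\ge3$. On the other hand, the ratio cannot be brought arbitrarily close to one.

\begin{theorem}\label{thm:hard}
Fix $m\ge2$, and consider sequential instances with processing times in $\{1,2\}$.
\begin{enumerate}[label=(\alph*),nosep]
\item There is no polynomial-time approximation scheme unless $\mathrm{NP}\subseteq\bigcap_{\xi>0}\mathrm{BPTIME}(2^{n^\xi})$.
\item Under the variant of the Unique Games Conjecture of Bansal and Khot~\cite{BK09}, it is NP-hard to achieve any constant ratio below $1+(m-1)/(10m)$.
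\end{enumerate}
\end{theorem}

Under the conjecture in (b), and if NP has no quasi-polynomial-time algorithms, the best ratio attainable in quasi-polynomial time thus lies between $1.05$ and $1.929$ for every fixed $m\ge2$. We do not determine its exact value. We also leave open whether Theorem~\ref{thm:alg} holds in polynomial time and whether $\mathrm P\ne\mathrm{NP}$ suffices in Theorem~\ref{thm:hard}.

The algorithm first computes a \emph{plan}. A plan fixes the position and allocation of some jobs and collects the others in \emph{bags}, for which it reserves only processor time. From the plan we build two schedules. The first saves a constant fraction on the fixed jobs, and the second saves a constant fraction on the bags. The shorter one stays below twice the optimum.

For arbitrary $m$, Graham~\cite{Gra66} proved the ratio $2-1/m$ for sequential jobs. Svensson~\cite{Sve11} showed that every constant ratio below two is NP-hard under the Bansal--Khot conjecture, so some restriction on $m$ is needed in Theorem~\ref{thm:alg}. For moldable jobs with monotone times and work, Lep\`ere, Trystram, and Woeginger~\cite{LTW02} obtained the ratio $3+\sqrt5$. Jansen and Zhang~\cite{JZ06} lowered it to $4.7306$, and Chen~\cite{Che18} reported ratios approaching $2+\sqrt2$. For concave speedup, Jansen and Zhang~\cite{JZ12} obtained $3.292$. For the more general convex model, Chen~\cite{Che26} obtained $3.017$ and Jansen and Ohnesorge~\cite{JO26} obtained $2.8027$. These algorithms run in polynomial time. The last paper is the starting point of the present one.

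The approximability of precedence scheduling is the first problem in the list of Schuurman and Woeginger~\cite{SW99}. For fixed $m$ and unit jobs, Levey and Rothvoss~\cite{LR16} found a $(1+\varepsilon)$-approximation in nearly quasi-polynomial time. It was accelerated and simplified by Garg~\cite{Gar18}, Li~\cite{Li21}, and Das and Wiese~\cite{DW22}. Recent preprints solve the unit case exactly in polynomial time, for $m=3$~\cite{OAI26} and for every fixed $m$~\cite{Jan26}. Theorem~\ref{thm:hard} shows that a second job length already destroys the approximation scheme.

\paragraph{Closest Earlier Work.}
Kulkarni, Li, Tarnawski, and Ye~\cite{KLTY20} extended the scheme of~\cite{LR16} to arbitrary lengths when jobs may be preempted without migration. They left the nonpreemptive problem open and gave evidence that Sherali--Adams relaxations do not yield a polynomial-time scheme for it.

Our computation of a plan adapts this line of work. Breaking long chains, discarding a middle range of levels, and reinserting discarded jobs come from~\cite{LR16}. Guessing in place of LP conditioning follows~\cite{Li21,DW22}. The main new step is the pair of conversions into nonpreemptive schedules. One of them caps allocations as in~\cite{LTW02}.

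Ullman~\cite{Ull75} proved that the exact problem with two processors and lengths in $\{1,2\}$ is NP-hard. Our reduction uses the rigid skeleton familiar from his work and from the clique reductions of Lenstra and Rinnooy Kan~\cite{LRK78}. We show that such a skeleton preserves a constant gap, and we obtain the gap from Khot~\cite{Kho06} and from~\cite{BK09}. Amb\"uhl, Mastrolilli, and Svensson~\cite{AMS07} previously applied Khot's theorem to weighted completion time on one machine.

\paragraph{Organisation.}
Section~\ref{sec:alg} describes the algorithm, leaving one parameter $\kappa$ free. Section~\ref{sec:analysis} analyses the plan and both schedules, Section~\ref{sec:par} chooses $\kappa$, and Section~\ref{sec:final} proves Theorem~\ref{thm:alg}. Section~\ref{sec:hard} proves Theorem~\ref{thm:hard} and can be read independently.

\section{The Algorithm}\label{sec:alg}

Let $\OPT$ be the optimal makespan. Write $i\prec j$ if a directed path leads from $i$ to $j$. Every set of jobs inherits this order, and a \emph{chain} is a totally ordered set. The \emph{size} of job $j$ is $x_j=t_j(1)$, and $x(Z)=\sum_{j\in Z}x_j$. Monotonicity gives
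\begin{equation}\label{eq:basic}
x_j\le p\,t_j(p)\le m\,t_j(p),\qquad x(J)/m\le\OPT\le x(J).
\end{equation}
The algorithm may \emph{omit} jobs. They are reinserted at the end, each at a cost of at most its size (Lemma~\ref{lem:insert}).

For a rational $0<\varepsilon\le1$, set
\begin{equation}\label{eq:constants}
\begin{gathered}
K=\lceil 3m/\varepsilon\rceil,\qquad H=K+\lceil\log_2(n/\varepsilon)\rceil,\qquad N=\lceil 9m^2H/\varepsilon\rceil,\\
T=N^H,\qquad q=16mK^2N^{2K+2}.
\end{gathered}
\end{equation}
By~\eqref{eq:basic}, one of $O(\varepsilon^{-1}\log m)$ rescalings of time satisfies
\begin{equation}\label{eq:scale}
T/(1+2\varepsilon)^2\le\OPT\le T/(1+2\varepsilon).
\end{equation}
We try all of them. Jobs with $x_j<N^K$ are \emph{tiny} and are omitted at once. Their total size is at most $nN^K\le\varepsilon T$. Let $J_0$ be the set of remaining jobs.

For $0\le i\le H$, the \emph{points of level $i$} are the multiples of $N^{H-i}$ in $[0,T]$. They divide $[0,T]$ into the closed \emph{cells of level $i$}. Given an \emph{offset} $o\in\{1,\ldots,K\}$, the \emph{block levels} are $0$ and the levels $i\ge1$ with $i\equiv o\pmod K$. Their cells are called \emph{blocks}. The \emph{children} of a block are the blocks of the next block level that it contains. This defines a tree with root $[0,T]$ and at most $H$ levels of inner blocks. An inner block has between $N$ and $N^K$ children, and a leaf has length at most $N^{K-1}$.

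A \emph{box} for job $j$ consists of a width $u_j\in\{1,\ldots,m\}$ and an interval $I_j\subseteq[0,T]$ with integer endpoints and $|I_j|\ge(1+\varepsilon)t_j(u_j)$. Its \emph{area inside} an interval $B$ is $u_j|I_j\cap B|$. In sequential instances we allow only $u_j=1$.

\begin{definition}[Plan]
A plan gives boxes to some jobs of $J_0$, distributes some others among the \emph{bags} $F(B)$ of the blocks $B$, and omits the rest. The bag of the root is empty. With $I_j=B$ for $j\in F(B)$, the following conditions hold.
\begin{enumerate}[label=(P\arabic*),nosep]
\item The boxes covering any nonintegral time have total width at most $m$.
\item If $i\prec j$ and neither job is omitted, then $I_i$ ends no later than $I_j$ begins, or both jobs lie in the same bag.
\item Every chain in $F(B)$ has size at most $|B|/N$.
\item For every block $B$, the area of all boxes inside $B$ plus the size of the bags of $B$ and its descendants is at most $m|B|$.
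\end{enumerate}
\end{definition}

\subsection{Computing a Plan}

Let $P$ be a set of jobs with boxes. The \emph{$P$-window} of a job $j\notin P$ is $[r_j,d_j]$. Here $r_j$ is the latest end of a box of a predecessor in $P$, or $0$ if there is none. Similarly, $d_j$ is the earliest beginning of a box of a successor in $P$, or $T$ if there is none. For $i,j\notin P$, transitivity gives
\begin{equation}\label{eq:windows}
i\prec j\quad\Longrightarrow\quad r_i\le r_j\ \text{ and }\ d_i\le d_j.
\end{equation}

Algorithm~\ref{alg:plan} receives a block $B$, the boxes $P$ chosen by earlier calls, a set $X$ of jobs whose $P$-windows lie in $B$, and an area budget $\omega$. The root call is $\Plan([0,T],\emptyset,J_0,mT)$.

The procedure fills bags from a set $Y$ with capacities $v_c$ by the following \emph{deadline rule}. Treat the sizes as divisible and visit the children $c$ of $B$ from left to right. Assign up to $v_c$ units to $c$, taken from the unassigned parts of those jobs in $Y$ whose windows contain $c$. Serve these jobs in order of $d_j$, breaking ties by a fixed topological order. The bag $F(c)$ consists of the jobs assigned entirely to $c$. Jobs of $Y$ that enter no bag are omitted.

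\begin{algorithm}[H]
\caption{$\Plan(B,P,X,\omega)$}\label{alg:plan}
\begin{algorithmic}[1]
\If{$B$ is a leaf}
\State Fail if the area of $P$ inside $B$ exceeds $\omega$; otherwise omit $X$ and return.
\EndIf
\For{each extension $P'$ of $P$ by boxes for at most $q$ jobs of $X$ that obeys (P1) and (P2)}
\State Compute the $P'$-windows of $X\setminus P'$; skip $P'$ if some $r_j\ge d_j$.
\State For each child $c$, let $X_c$ contain the jobs whose windows lie in the interior of $c$.
\State Let $Y$ be the rest of $X\setminus P'$; skip $P'$ if $Y$ has a chain of size greater than $|c|/N$.
\For{all integers $v_c,\omega_c\ge0$ with $v_c+\omega_c\le m|c|$ and $\sum_c(v_c+\omega_c)\le\omega$}
\State Fill the bags $F(c)$ from $Y$ by the deadline rule.
\State Call $\Plan(c,P',X_c,\omega_c)$ for all $c$; record the combined result if none fails.
\EndFor
\EndFor
\State \Return a recorded result of least omitted size; fail if there is none.
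\end{algorithmic}
\end{algorithm}

We then \emph{clean} the plan so that boxes align with blocks. Call a job \emph{awkward} if $|B|/N\le x_j<N|B|$ for some block $B$ other than the root. Omit all awkward jobs. For any other boxed job $j$, let $g$ be the largest block length with $Ng\le x_j$. It exists because $j$ is not tiny, and $g<T$ because $x_j\le mT$. Let $G$ be the next larger block length. Since $j$ is not awkward,
\begin{equation}\label{eq:small}
G=T\quad\text{or}\quad x_j<G/N.
\end{equation}
Omit $j$ if the interior of $I_j$ contains a multiple of $G$. Otherwise $I_j$ lies in a block of length $G$, the \emph{home} of $j$. Shrink $I_j$ to the union of the children of its home that it contains. Since $\varepsilon t_j(u_j)\ge\varepsilon Ng/m\ge(3m+2)g$, the shrunken interval satisfies
\begin{equation}\label{eq:slack}
|I_j|\ge t_j(u_j)+3mg.
\end{equation}
Conditions (P1)--(P4) remain valid.

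\subsection{Two Schedules from One Plan}

The \emph{jobs of a block} $B$ are those whose home or bag is $B$ or a descendant of $B$. Let $s(B)$ be the total box area of the boxed jobs of $B$, and let $f(B)$ be the total size of its other jobs. Leaves have no jobs, by (P3). A box whose home is a proper ancestor of $B$ either covers $B$ or avoids its interior. Let $k(B)$ be $m$ minus the total width of those that cover $B$. Condition (P4) becomes
\begin{equation}\label{eq:capacity}
s(B)+f(B)\le k(B)|B|.
\end{equation}

Both procedures below schedule the jobs of $B$ on a given number $a$ of processors. Each has a \emph{target length}, and we pad its output with idle time to exactly this length. Section~\ref{sec:analysis} shows that the targets are never exceeded. The children of $B$ are treated in order, and the time devoted to a child is its \emph{phase}. A job with home $B$ that finishes during a phase \emph{holds} its processors until that phase ends.

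The bag $F(B)$ is executed in one or two \emph{rectangles}, each consisting of some processors reserved for a time interval. In each rectangle we list-schedule the jobs of $F(B)$ that have not yet started, using one processor per job. We omit the jobs still running when a rectangle ends, as well as those that never start.

\paragraph{Batching the bags.}
The procedure $\Batch(B,a)$ requires $k(B)\le a\le m$ and has target length
\begin{equation}\label{eq:L}
L_a(B)=|B|+\frac{s(B)/2+f(B)}{a}.
\end{equation}
If $a=0$, then $B$ has no jobs and we read the fraction as zero. For each child $c$ in turn, start every job $j$ with home $B$ whose box begins with $c$, on $u_j$ processors. Then run $\Batch(c,a_c)$ on the $a_c$ processors that are not held. After the last phase, append a rectangle with $a$ processors and area $x(F(B))$.

\paragraph{Spreading the bags.}
The second procedure runs the bag beside the other jobs, which may then have fewer processors than planned. Put $\beta=1$ for sequential instances and $\beta=2$ otherwise. Let $0<\kappa<1$ be a rational number with
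\begin{equation}\label{eq:kappa}
\beta\kappa\le(1-\kappa)^2,\qquad \kappa\le(1-\kappa)^3.
\end{equation}
A \emph{segment} $Q$ of $B$ is a possibly empty sequence of consecutive children, and $|Q|$ is their total length. Put $f(Q)=\sum_{c\in Q}f(c)$. Let $s(Q)$ be $\sum_{c\in Q}s(c)$ plus the area inside $Q$ of the boxes with home $B$. For a block or segment $Z$ and $1\le a\le m$, define
\begin{equation}\label{eq:M}
\ell(Z)=|Z|-\frac{\kappa f(Z)}m,\qquad
M_a(Z)=\frac{\beta s(Z)+f(Z)+(a-1)\ell(Z)}{a}.
\end{equation}
These quantities are additive over adjacent segments. By (P4), $s(Z)+f(Z)\le m|Z|$, and therefore
\begin{equation}\label{eq:ell}
m\,\ell(Z)\ge s(Z)+(1-\kappa)f(Z),\qquad M_a(Z)\le3m|Z|.
\end{equation}

The subroutine $\Sweep(Q,a)$ has target length $M_a(Q)$. It performs two steps for each $c\in Q$ in turn.
\begin{enumerate}
\item Take, one after another, the jobs $j$ with home $B$ whose boxes lie in $Q$ and begin with $c$. Wait until $p_j=\min\{u_j,\lceil a/2\rceil\}$ processors are free, and start $j$ on them. If $p_j<u_j$, also wait until $j$ finishes.
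\item Wait until some processor is free, and run $\Spread(c,a_c)$ on all $a_c$ free processors. If $a_c<a$ and this phase is shorter than $|c|$, extend it to length $|c|$.
\end{enumerate}
A job that finishes during a wait releases its processors immediately.

The procedure $\Spread(B,a)$ has target length $M_a(B)$. If $F(B)$ is empty, it sweeps all children on $a$ processors. Otherwise put $h=\lceil\kappa(a-1)\rceil\le a-1$. Let $Q$ be the longest initial segment with
\[
h\,M_{a-h}(Q)\le x(F(B)),
\]
and let $Q'$ consist of the other children. Omit the jobs with home $B$ whose boxes cover children of both segments. Run $\Sweep(Q,a-h)$ beside a rectangle of the same length with $h$ processors. If $Q'$ is nonempty, continue with $\Sweep(Q',a)$. If it is empty, append a rectangle with $a$ processors that brings the total rectangle area to $x(F(B))$.

\begin{algorithm}[H]
\caption{Planning with Two Conversions}\label{alg:main}
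\begin{algorithmic}[1]
\For{each rescaling and each offset $o$}
\State Omit the tiny jobs and make the root call of $\Plan$; skip this iteration if it fails.
\State Clean the plan, and compute $\Batch([0,T],m)$ and $\Spread([0,T],m)$.
\State Reinsert the omitted jobs into each of the two schedules.
\EndFor
\State \Return the shortest schedule found, measured in the original time scale.
\end{algorithmic}
\end{algorithm}

\section{Parameterised Analysis}\label{sec:analysis}

We first price the omitted jobs. We then show that the plan omits little, and finally that both conversions meet their targets.

\begin{lemma}\label{lem:insert}
A job $j$ can be added to a feasible schedule of any set of other jobs while increasing the makespan by at most $x_j$.
\end{lemma}
\begin{proof}
Let $\tau$ be the latest completion time of a scheduled predecessor of $j$, or zero if there is none. By transitivity, no successor of $j$ starts before $\tau$. Delay all jobs that start at or after $\tau$ by $x_j$. This preserves precedence. It also preserves capacity, because an undelayed job running at a time $t\ge\tau+x_j$ was also running at $t-x_j$. Only undelayed jobs run during $[\tau,\tau+x_j)$. They leave a processor free, since either $\tau=0$ or a job finishes at $\tau$. Run $j$ on this processor.
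\end{proof}

\begin{lemma}\label{lem:valid}
If the root call of $\Plan$ succeeds, it returns a plan.
\end{lemma}
\begin{proof}
We show by induction that the result of a successful call $\Plan(B,P,X,\omega)$, together with $P$, has the following properties. Each placed job of $X$ has its interval inside its $P$-window. Conditions (P1)--(P3) hold, and (P4) holds for the proper descendants of $B$. Finally, the box area inside $B$ plus the size of the bags of proper descendants is at most $\omega$.

Leaves are immediate. At an inner block, the new boxes lie in their $P$-windows by (P2), and all other placed jobs lie in their $P'$-windows. Calls for different children create boxes with disjoint interiors, so (P1) holds. The chain test gives (P3). The inequalities on $v_c$ and $\omega_c$ give (P4) and the budget bound.

It remains to check (P2) for placed jobs $i\prec j$. Windows settle the case in which one of them belongs to $P'$, and induction settles the case in which both belong to the same $X_c$. If they belong to different sets $X_c$, then~\eqref{eq:windows} puts the two children in the correct order. If $i\in X_{c'}$ and $j\in F(c)$, then $c'$ begins strictly before $r_i\le r_j$, whereas $c$ begins at or after $r_j$. Hence $c'$ precedes $c$. The case $i\in F(c)$, $j\in X_{c'}$ is symmetric.

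Suppose finally that $j\in F(c)$ and $i\in F(c')$ for a later child $c'$. By~\eqref{eq:windows}, the window of $i$ contains $c$, and $i$ has priority over $j$. The deadline rule would have served $i$ at $c$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:loss}
Assume~\eqref{eq:scale}. For some offset, the root call succeeds and the cleaned plan omits jobs of $J_0$ of total size at most $\varepsilon T+6mHT/N$.
\end{lemma}
\begin{proof}
Take an optimal schedule, using one processor per job if the instance is sequential. Multiply all start and completion times by $1+2\varepsilon$, and round the intervals of the jobs in $J_0$ inwards to integers. Since $\varepsilon t_j(p)\ge2$ for these jobs, we obtain \emph{reference boxes} for all of $J_0$ that satisfy (P1) and (P2). The area of each is at least the size of its job.

We now \emph{mark} some jobs, independently of the offset. Windows refer to the reference boxes of the currently marked jobs. They can only shrink, and each contains the reference box of its job. There are $H$ stages, in which jobs also receive ranks. At the start of stage $i$, the window of every unranked job lies in a cell $E$ of level $i-1$. Let $X(E)$ be the set of these jobs for $E$, so that $x(X(E))\le m|E|$. Put $\delta=1/(2KN^{K+2})$.

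For each such cell $E$ and each of the $N+1$ points $z\in E$ of level $i$, first mark the at most $2m$ jobs of $X(E)$ whose closed reference intervals contain $z$. Then consider the unmarked jobs of $X(E)$ whose windows contain $z$. While they include a chain of size greater than $\delta|E|$, mark its last member with a box to the left of $z$ and its first member with a box to the right of $z$, where these exist. Afterwards no unmarked member of the chain has $z$ in its window. There are thus at most $m/\delta$ rounds, and the pair $(E,z)$ causes at most $4m/\delta$ marks.

At the end of stage $i$, give rank $i$ to every unranked job that is marked or has a point of level $i$ in its window. The windows of the other unranked jobs lie in the interiors of cells of level $i$, as the next stage requires. Every job has a rank after stage $H$. By construction, a chain of unmarked jobs of rank $i$ in $X(E)$ has size at most $2N\delta|E|$.

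\begin{claim}\label{cl:persist}
If the window of an unmarked job $j$ contains a point $z$ of level $i$ after stage $i$, then marks made in later stages do not remove $z$ from it.
\end{claim}
\begin{proof}
Let $j'\prec j$ be marked later. After stage $i$, its window lay in the interior of a cell of level $i$, and $r_{j'}\le r_j\le z$. This cell begins before $z$ and hence ends at or before $z$. The same is then true of the box of $j'$. Successors are symmetric.
\end{proof}

Call a job \emph{critical} if its rank is a block level. Each job is critical for one offset and awkward for at most two. We can therefore fix an offset for which the size of the critical jobs plus the size of the awkward jobs is at most $3mT/K\le\varepsilon T$.

We exhibit one choice in each call. Consider the call for a block $B$ of level $b$ with job set $X(B)$, and let $b'$ be the level of its children. Add to $P$ the reference boxes of the marked jobs of $X(B)$ of rank at most $b'$. At most $K$ stages are involved, each with at most $2N^K$ pairs $(E,z)$ inside $B$. Hence at most $8mKN^K/\delta=q$ boxes are added.

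The marked jobs of rank at most $b'$ that are missing from $P'$ have boxes outside $B$. They do not affect windows that lie in $B$. The call therefore computes exactly the windows that its jobs have after stage $b'$. By Claim~\ref{cl:persist}, the set $X_c$ equals $X(c)$, and $Y$ consists of the unmarked jobs of $X(B)$ of rank at most $b'$. Splitting a chain in $Y$ by ranks and cells bounds its size by
\[
2KN\delta|B|=|B|/N^{K+1}\le|c|/N.
\]
Thus $P'$ passes both tests. Let $v_c$ be the reference area of $Y$ inside $c$, and let $\omega_c$ be that of $P'\cup X_c$. These integers satisfy the required inequalities, because $\sum_c(v_c+\omega_c)$ is the reference area of $P\cup X(B)$ inside $B$. The calls for leaves succeed. They receive no jobs, since every box is longer than a leaf.

\begin{claim}\label{cl:deadline}
For this choice, the size omitted from $Y$ is at most the size of the critical jobs in $Y$ plus $5m|B|/N$.
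\end{claim}
\begin{proof}
The children available to a job are consecutive. In this situation, greedy assignment by earliest deadline maximises the assigned amount~\cite{Glo67}. By the deficiency form of Hall's theorem, the unassigned amount is the maximum over $Z\subseteq Y$ of
\begin{equation}\label{eq:hall}
x(Z)-\sum_{c\in\Gamma(Z)}v_c,
\end{equation}
where $\Gamma(Z)$ is the set of children contained in the window of some job of $Z$.

Suppose that $Z$ contains no critical job. By Claim~\ref{cl:persist}, each of its windows contains a point of level $b'-1$. There are at most $2|B|/(N|c|)$ such points in $B$. For each such point $z$, the windows of $Z$ containing $z$ unite to an interval. Since $z$ is an endpoint of a child, every child inside this interval belongs to $\Gamma(Z)$. At most two further children overlap it in positive length. The reference area of $Z$ outside $\Gamma(Z)$ is thus at most $4m|B|/N$, and this bounds~\eqref{eq:hall}. Adding critical jobs to $Z$ increases~\eqref{eq:hall} by at most their size.

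It remains to count jobs that receive a positive amount but enter no bag. Such a job is the last one served at the first child that serves it. There is at most one per child, and its size is at most $|c|/N$. These jobs add at most $|B|/N$.
\end{proof}

Each call returns a result of least omitted size. Summing Claim~\ref{cl:deadline} over all inner blocks therefore bounds the omitted size by the size of the critical jobs plus $5mHT/N$. Cleaning omits the awkward jobs. For each block length $G<T$, it also omits at most $m$ jobs per interior multiple of $G$, each of size below $G/N$ by~\eqref{eq:small}. These add at most $mHT/N$.
\end{proof}

\subsection{Bounding the Two Schedules}

\begin{lemma}\label{lem:rect}
Let $\theta\ge0$. If the one or two consecutive rectangles for $F(B)$ have total area at least $x(F(B))-\theta$, then the size omitted from $F(B)$ is at most $\theta+4m|B|/N$.
\end{lemma}
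\begin{proof}
Put $\chi=|B|/N$. By (P3), the jobs running at the end of a rectangle have total size at most $m\chi$. Suppose that some job never starts. Then neither list schedule finishes within its rectangle. By Graham's argument~\cite{Gra66}, the times at which a list schedule leaves a processor idle are covered by the executions of one chain. Each rectangle thus has idle area at most $m\chi$. The jobs that never start therefore have size at most $\theta+2m\chi$.
\end{proof}

For precedence, it suffices in both procedures to show that a job with home $B$ finishes by the end of the phase of the last child in its box. It starts after the phases of all children before its box, so (P2) and induction then give every relation among the jobs of $B$ outside $F(B)$. By (P2), a job in $F(B)$ is unrelated to those jobs. Relations within $F(B)$ are respected by list scheduling.

In the first schedule, no phase lasts more than twice as long as planned. At least half of the work of a boxed job therefore falls into time that the term $|B|$ already pays for.

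\begin{lemma}\label{lem:batch}
For $k(B)\le a\le m$, the procedure $\Batch(B,a)$ produces a feasible schedule within its target length $L_a(B)$. Apart from its recursive calls, it omits size at most $4m|B|/N$.
\end{lemma}
\begin{proof}
We use induction on the height of $B$. Blocks without jobs are trivial. Otherwise $a\ge1$. Let $g$ be the length of a child, and let $\tau_c$ be the length of the phase of $c$. We verify from left to right that
\[
a_c\ge k(c),\qquad g\le\tau_c\le2g.
\]
All earlier phases have length at least $g$. By~\eqref{eq:slack}, every job with home $B$ whose box ends before $c$ has therefore finished in time and released its processors. Only jobs whose boxes cover $c$ hold processors during its phase. Their total width is $k(B)-k(c)$, so they fit and $a_c\ge k(c)$. Now~\eqref{eq:capacity} gives $g\le L_{a_c}(c)\le2g$.

Since $\tau_c-g\le\tau_c/2$, we obtain
\[
a(\tau_c-g)=a_c(\tau_c-g)+(a-a_c)(\tau_c-g)
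\le\frac{s(c)}2+f(c)+\frac{(a-a_c)\tau_c}{2}.
\]
The sum $\sum_c(a-a_c)\tau_c$ is the processor time held by the jobs with home $B$. Job $j$ holds its processors for at most $t_j(u_j)+2g\le|I_j|$ time units, so this sum is at most the area of their boxes. Consequently
\[
a\Bigl(\sum_c\tau_c-|B|\Bigr)\le\frac{s(B)}2+f(B)-x(F(B)).
\]
Adding the rectangle gives the target length. Lemma~\ref{lem:rect} bounds the omitted size.
\end{proof}

In the second schedule, the term $(a-1)\ell$ in~\eqref{eq:M} is an allowance for idle processors. Giving $h$ processors to a bag during a segment $Q$ saves $h\,\ell(Q)$ of this allowance.

\begin{lemma}\label{lem:spread}
Assume~\eqref{eq:kappa}. For $1\le a\le m$, the procedure $\Spread(B,a)$ produces a feasible schedule within its target length $M_a(B)$. Apart from its recursive calls, it omits size at most $6m^2|B|/N$.
\end{lemma}
\begin{proof}
We again use induction on the height. Leaves are trivial, so let $B$ have children of length $g$.

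\begin{claim}\label{cl:sweep}
For every segment $Q$ of $B$ and every $1\le a\le m$, the subroutine $\Sweep(Q,a)$ produces a feasible schedule of length at most $M_a(Q)$.
\end{claim}
\begin{proof}
A job with $p_j<u_j$ finishes before the next phase begins. Every phase during which another job holds processors lasts at least $g$. By~\eqref{eq:slack}, such a job finishes by the end of the phase of its last child. The schedule is therefore feasible.

By~\eqref{eq:ell}, no phase is longer than $3mg$. Monotonicity and~\eqref{eq:slack} bound the processor time held by job $j$ by
\[
p_j\bigl(t_j(p_j)+3mg\bigr)\le u_j\bigl(t_j(u_j)+3mg\bigr)\le u_j|I_j|.
\]
During a wait, either fewer than $\lceil a/2\rceil$ processors are free or a job is running on $\lceil a/2\rceil$ processors. Thus at least $a/2$ processors are held. In a sequential instance all widths are one, and a wait occurs only if all $a$ processors are held. It follows that $a$ times the length of the schedule is at most
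\[
\beta\sum_j u_j|I_j|+\sum_{c\in Q}a_c\tau_c,
\]
where $j$ ranges over the jobs started in Step 1 and $\tau_c$ is the length of the phase of $c$.

It remains to show that $a_c\tau_c\le aM_a(c)$. If the phase is not extended, then $a_c\tau_c=a_cM_{a_c}(c)\le aM_a(c)$, since $\ell(c)\ge0$. If it is extended, then $a_c\le a-1$ and
\[
a_c\tau_c\le(a-1)g\le(a-1)\ell(c)+f(c)\le aM_a(c).
\]
Summing gives at most $aM_a(Q)$.
\end{proof}

This proves the lemma if $F(B)$ is empty. Otherwise let $y\le x(F(B))$ be the total area of the rectangles. By Claim~\ref{cl:sweep}, $a$ times the length of the schedule is
\[
y+(a-h)M_{a-h}(Q)+aM_a(Q')=y+aM_a(Q)+aM_a(Q')-h\,\ell(Q).
\]
On the other hand,
\[
aM_a(B)=aM_a(Q)+aM_a(Q')+\Bigl(1-\frac{\kappa(a-1)}m\Bigr)x(F(B)).
\]
The last coefficient is positive, so it suffices to prove
\begin{equation}\label{eq:gain}
\frac{\kappa(a-1)}m\,y\le h\,\ell(Q).
\end{equation}

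If $Q'$ is empty, then (P4) gives $y=x(F(B))\le m|B|-f(Q)\le m\,\ell(Q)$. Inequality~\eqref{eq:gain} follows from $h\ge\kappa(a-1)$.

If $Q'$ is nonempty, then $y=hM_{a-h}(Q)$. By~\eqref{eq:kappa} and~\eqref{eq:ell},
\[
\kappa\bigl(\beta s(Q)+f(Q)\bigr)\le(1-\kappa)^2\bigl(s(Q)+(1-\kappa)f(Q)\bigr)\le(1-\kappa)^2m\,\ell(Q).
\]
Since $a-h\ge(1-\kappa)(a-1)$, this yields
\[
\frac{\kappa(a-1)}mM_{a-h}(Q)
\le\frac{\kappa(a-1)}m\Bigl(\ell(Q)+\frac{\beta s(Q)+f(Q)}{a-h}\Bigr)
\le\kappa\,\ell(Q)+(1-\kappa)\ell(Q).
\]
Multiplying by $h$ proves~\eqref{eq:gain}.

We finally bound the omitted size. Since $F(B)$ is nonempty, $B$ is not the root. At most $m$ boxes with home $B$ cross from $Q$ to $Q'$, and by~\eqref{eq:small} their jobs have total size at most $m|B|/N$. The maximality of $Q$ and~\eqref{eq:ell} give $x(F(B))-y\le3mhg\le3m^2|B|/N$. With Lemma~\ref{lem:rect}, the total is at most $(3m^2+5m)|B|/N\le6m^2|B|/N$.
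\end{proof}

\section{Choosing the Parameters}\label{sec:par}

We take $\kappa=1/4$ if $\beta=2$, and $\kappa=3/10$ if $\beta=1$. In the first case,~\eqref{eq:kappa} reads $1/2\le9/16$ and $1/4\le27/64$. In the second, it reads $3/10\le49/100$ and $3/10\le343/1000$. Write $\rho=\rho_m$ or $\rho=\rho'_m$ accordingly.

\begin{lemma}\label{lem:balance}
For the root $B=[0,T]$ of every cleaned plan, $\min\{L_m(B),M_m(B)\}\le\rho T$.
\end{lemma}
\begin{proof}
Put $\sigma=s(B)/(mT)$ and $\bar\kappa=\kappa(1-1/m)$. By~\eqref{eq:capacity}, $f(B)\le(1-\sigma)mT$. Both target lengths increase with $f(B)$, so
\[
\frac{L_m(B)}T\le2-\frac\sigma2,\qquad
\frac{M_m(B)}T\le2-\frac1m-\bar\kappa+(\beta-1+\bar\kappa)\sigma.
\]
The first bound decreases with $\sigma$ and the second increases. Their minimum is at most their common value at the crossing point, which is
\[
2-\frac{1/m+\bar\kappa}{2\beta-1+2\bar\kappa}.
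\]
Substituting the two choices of $(\beta,\kappa)$ gives~\eqref{eq:ratios}.
\end{proof}

\section{The Approximation Guarantee and Running Time}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Every schedule built by Algorithm~\ref{alg:main} is feasible by Lemmas~\ref{lem:insert}, \ref{lem:valid}, \ref{lem:batch}, and~\ref{lem:spread}. Consider a rescaling that satisfies~\eqref{eq:scale} and the offset from Lemma~\ref{lem:loss}. Each conversion visits every block once, so it omits size at most $6m^2HT/N$. Together with the tiny jobs and the jobs omitted by the cleaned plan, the omitted size is at most
\[
2\varepsilon T+(6m+6m^2)HT/N\le3\varepsilon T.
\]
By Lemmas~\ref{lem:insert} and~\ref{lem:balance}, one of the two completed schedules has makespan at most
\[
(\rho+3\varepsilon)T\le(\rho+3\varepsilon)(1+2\varepsilon)^2\OPT.
\]
Dividing $\varepsilon$ by an absolute constant gives the stated ratios.

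For fixed $m$ and $\varepsilon$, both $H$ and $N$ are $O(\log n)$. A call of $\Plan$ examines at most
\[
(nmT^2+1)^q\,(mT+1)^{2N^K}=2^{(\log n)^{O(K)}}
\]
choices and makes at most $N^K$ recursive calls for each. The recursion has depth at most $H$, so the total number of calls is also $2^{(\log n)^{O(K)}}$. Windows, longest chains, the deadline rule, both conversions, and the reinsertions take time polynomial in $T$ and the input length. Since $K=O(m/\varepsilon)$, the running time follows.
\end{proof}

\section{Excluding an Approximation Scheme}\label{sec:hard}

Consider a bipartite graph with sides $U$ and $V$. A set $A\subseteq U$ \emph{covers} a vertex of $V$ if it contains all neighbours of that vertex. Let $\cov(\alpha)$ be the largest fraction of $V$ covered by a set of at most $\alpha|U|$ vertices. The next lemma transfers a gap in this function to the makespan. Put $w=m-1$ and $\mu=m/w\le2$.

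\begin{lemma}\label{lem:reduction}
Fix rationals $0<\alpha<1$, $0<\lambda\le1/2$, and $\eta>0$. From a bipartite graph one can construct, in polynomial time, an integer $D$ and a sequential instance on $m$ processors with times in $\{1,2\}$ such that
\begin{enumerate}[label=(\roman*),nosep]
\item if $\cov(\alpha)\ge\lambda$, then $\OPT=D$;
\item if $\OPT\le(1+\gamma)D$, then $\cov(\alpha+\theta)\ge\lambda-\theta$, where $\theta=5\mu\gamma+\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Replacing all vertices of one side by equally many twins does not change $\cov$. We may thus assume that $|U|=\nu\ge1/\eta$ and $|V|=2\nu$, and that $u=\alpha\nu$ and $v=2\lambda\nu$ are integers. Put $D=4\nu+v\le5\nu$.

Create $w$ jobs of length two for each vertex of $U$ and $w$ unit jobs for each vertex of $V$. For each edge, all jobs of its endpoint in $U$ precede all jobs of its endpoint in $V$. Add a \emph{skeleton} of $D$ layers of unit jobs, in which every job of a layer precedes every job of the next. A \emph{thin} layer has one job and a \emph{full} layer has $m$. The first $2u$ layers are thin. They are followed by $v$ pairs, each consisting of a full layer and then a thin layer. The remaining $2(\nu-u)+(2\nu-v)$ layers are thin. The total work is $mD$.

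For (i), choose $u$ vertices of $U$ that cover $v$ vertices of $V$. Run the skeleton without delay, which leaves $w$ processors free beside each thin layer. Place the jobs of the $u$ chosen vertices beside the first $2u$ layers, and the jobs of the $v$ covered vertices beside the thin layers of the pairs. Beside the remaining layers, place the other $U$-jobs and then the other $V$-jobs.

For (ii), take a schedule of makespan at most $D+\Delta$, where $\Delta=\gamma D$. We may assume that each job uses one processor. Rounding all start times down preserves feasibility, so we may also assume that jobs occupy unit time slots. The \emph{closing slot} of a layer is the last slot containing one of its jobs. Closing slots are strictly increasing along the skeleton.

Let $\tau=2u+2v+\Delta'$ be the completion time of the last pair. Each later layer needs its own slot, so $0\le\Delta'\le\Delta$. Exactly $\Delta'$ slots before $\tau$ close no layer. Call these slots and the $v$ closing slots of full layers \emph{special}. All $mv$ jobs of full layers run in special slots, which leaves room there for at most $m\Delta'$ units of other work.

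We count the $U$-jobs that start before $\tau$. At most $m\Delta'$ of them use a special slot, and at most $w$ run across $\tau$. Every other one occupies the closing slots of two consecutive thin layers. Before $\tau$, such layers occur only among the first $2u$, so there are at most $wu$ jobs of this kind. In total, at most
\begin{equation}\label{eq:ujobs}
wu+m\Delta'+w
\end{equation}
$U$-jobs start before $\tau$. Let $A\subseteq U$ contain the vertices all of whose jobs finish by $\tau$. Then $|A|\le u+\mu\Delta+1\le(\alpha+\theta)\nu$.

The whole schedule has idle area at most $m\Delta$, and the skeleton contributes $2u+v+mv$ units of work before $\tau$. By~\eqref{eq:ujobs}, the number of $V$-jobs completed by $\tau$ is at least
\begin{align*}
m\tau-m\Delta-(2u+v+mv)-2(wu+m\Delta'+w)
&=wv-m\Delta-m\Delta'-2w\\
&\ge w(v-2\mu\Delta-2).
\end{align*}
They belong to at least $v-2\mu\Delta-2\ge(\lambda-\theta)|V|$ vertices, and $A$ covers each of them.
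\end{proof}

We use two known sources of gaps. The first is Khot's quasi-random PCP.

\begin{theorem}[Khot~\cite{Kho06}]\label{thm:khot}
For every $\xi>0$ there are an integer $d$, which tends to infinity as $\xi\to0$, and a randomised reduction with the following properties. In time $2^{O(n^\xi)}$, it maps a SAT instance of size $n$ to a set of proof positions and a list of tests. Each test queries $d$ positions, and each query of a random test is uniformly distributed. With high probability:
\begin{itemize}[nosep]
\item if the instance is satisfiable, some set of half the positions contains all queries of at least a $(1-O(1/d))2^{-(d-1)}$ fraction of the tests;
\item otherwise, every such set contains all queries of at most a $2^{-d}+2^{-20d}$ fraction of the tests.
\end{itemize}
\end{theorem}

The second is the case of two parts in a theorem of Bansal and Khot. See also its restatement in~\cite[Section~2]{BN15}.

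\begin{theorem}[{Bansal and Khot~\cite[Section~7.2]{BK09}}]\label{thm:bk}
Under their variant of the Unique Games Conjecture, for every $\delta>0$ it is NP-hard to distinguish bipartite graphs with $\cov((1+\delta)/2)\ge(1-\delta)/2$ from those in which any $\delta|U|$ vertices of $U$ and any $\delta|V|$ vertices of $V$ are joined by an edge.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
For (a), let $U$ be the positions and $V$ the tests of Theorem~\ref{thm:khot}, with edges given by the queries. Put
\[
\alpha=\frac12,\qquad\lambda=\frac32\,2^{-d},\qquad\theta_0=\frac{2^{-d}}{4(d+1)}.
\]
If $\xi$ is small enough, satisfiable instances give $\cov(\alpha)\ge\lambda$. Any set containing at most a $\theta_0$ fraction of the positions meets at most a $d\theta_0$ fraction of the tests. Unsatisfiable instances therefore give
\[
\cov(\alpha+\theta_0)\le2^{-d}+2^{-20d}+d\theta_0<\lambda-\theta_0.
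\]
Apply Lemma~\ref{lem:reduction} with $\eta=\theta_0/2$ and $\gamma=\theta_0/20$, so that $\theta\le\theta_0$. Then $\OPT=D$ in the first case and $\OPT>(1+\gamma)D$ in the second. The constant $\gamma$ depends only on $\xi$. A polynomial-time approximation scheme would thus decide SAT in randomised time $2^{O(n^\xi)}$ for every $\xi>0$.

For (b), let $0<\gamma<1/(10\mu)=(m-1)/(10m)$. Choose rationals $\delta,\eta>0$ with $\theta=5\mu\gamma+\eta\le(1-3\delta)/2$. Apply Lemma~\ref{lem:reduction} to the graphs of Theorem~\ref{thm:bk}, with $\alpha=(1+\delta)/2$ and $\lambda=(1-\delta)/2$. In the first case, $\OPT=D$. In the second case, no edge joins a covered vertex to a vertex outside the covering set, so $\cov(1-\delta)<\delta$. Since $\alpha+\theta\le1-\delta$ and $\lambda-\theta\ge\delta$, it follows that $\OPT>(1+\gamma)D$.
\end{proof}

\section{Declaration of Generative AI Use}

This manuscript, including its proofs, was produced by an AI system. It has not been independently verified.

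\end{document}
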